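\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=32mm]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cl}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
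\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}

\title[Diffeomorphisms of $h$-cobordant manifolds]{Rational homotopy of diffeomorphism groups of $h$-cobordant manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $h$-cobordant closed smooth manifolds of dimension at least six with finite fundamental group have diffeomorphism groups whose identity components are rationally equivalent. For any fundamental group satisfying the Farrell--Jones conjecture, the rational homotopy groups agree in all degrees at least two. There is no restriction to a stable range. The proof shows that, rationally, an $h$-cobordism can be attached to all manifolds of a given tangential $2$-type at once, compatibly with embeddings.
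\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $W$ be an $h$-cobordism between closed smooth $d$-manifolds $M$ and $M'$. How much of the homotopy type of $\Diff(M)$ is shared by $\Diff(M')$? Mu\~noz-Ech\'aniz \cite{ME}, who credits the question to Malin, found examples in which the two mapping class groups are finite of different orders. He also observed that the \emph{block} diffeomorphism groups can differ only in $\pi_0$, because block concordance spaces are contractible. For ordinary diffeomorphisms this argument fails. The fibre of the restriction $\Diff(W)\to\Diff(M)$ is the concordance group $C(M')$, and algebraic $K$-theory gives access to it only in the concordance stable range (cf.\ \cite{WW}).

The model for a positive answer is a theorem of Dwyer and Szczarba \cite{DS}: homeomorphic smooth manifolds of dimension $d\neq4$ have rationally equivalent identity components $\Diff_0$ (see \cite{Kra} for a related result). We prove the analogue for $h$-cobordisms, in all degrees.

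\begin{thmx}\label{A}
Let $W$ be an $h$-cobordism between closed connected smooth manifolds $M$ and $M'$ of dimension $d\geq6$. Suppose that $\pi=\pi_1(M)$ is finite or, more generally, satisfies the $K$-theoretic Farrell--Jones conjecture with coefficients in $\Z$.
\begin{itemize}
\item[($i$)] For every $i\geq2$,
\[
\pi_i(\Diff(M))\otimes\Q\;\cong\;\pi_i(\Diff(M'))\otimes\Q .
\]
More precisely, $\pi_i(\Diff(W))\otimes\Q$ has a subspace which restricts isomorphically to both sides.
\item[($ii$)] If the centre of $\pi$ is a torsion group, the same holds for $i=1$, and so
\[
\Diff_0(M)\simeq_\Q\Diff_0(M').
\]
Moreover, the rationalisations of $B\Diff_0(M)$ and $B\Diff_0(M')$ have equivalent $s$-th Postnikov sections for every $s$.
\end{itemize}
\end{thmx}

\begin{rem}
Part ($ii$) applies to the examples of \cite{ME}. The Farrell--Jones conjecture is known for hyperbolic groups, CAT(0)-groups, virtually solvable groups and lattices in connected Lie groups, among others; see \cite[\S1]{LRRV} for references. We use it only to know that the torsion of $W$ is \emph{tame} in the sense of Definition \ref{tame}. Theorem \ref{A} holds for any $\pi$ when the torsion is tame. We make no claim about torsion in $\pi_i(\Diff(M))$, nor about $i=1$ when the centre has elements of infinite order.
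\end{rem}

\begin{rem}
Let $i\geq2$. By Theorem \ref{A}, every smooth $M$-bundle over $S^{i+1}$ extends to a $W$-bundle after pullback along a map of non-zero degree. It also follows that $\pi_i(C(M))\otimes\Q\cong\pi_i(C(M'))\otimes\Q$, since both groups are complements to the subspace in ($i$).
\end{rem}

\subsection{Natural $h$-cobordisms}
Throughout, $d\geq6$ and $\theta\colon B\to BO$ is a map which is injective on $\pi_2$ and bijective on higher homotopy groups, with $B$ connected and $\pi=\pi_1(B)$ finitely presented. A \emph{$\theta$-manifold} is a manifold $N$ with a lift $N\to B$ of its stable tangent bundle. We call it \emph{full} if this lift is $2$-connected. By Moore--Postnikov factorisation, every compact connected manifold is full for some $\theta$, its \emph{tangential $2$-type}. Let $\cN$ be the $\infty$-category of compact full $\theta$-manifolds of dimension $d$, possibly with boundary, and $\theta$-embeddings.

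Let $\cH(N)$ be the (unstable) space of $h$-cobordisms on $N$. Each $\tau\in\Wh(\pi)$ picks out a component $\cH_\tau(N)$, and this is a functor on $\cN$. A point of its homotopy limit would be a rule attaching an $h$-cobordism of torsion $\tau$ to every manifold in $\cN$, continuously and compatibly with embeddings. We construct such rules rationally. Write $L_rX$ for the $r$-th Postnikov section of the rationalisation of $X$.

\begin{defn}\label{tame}
An element $\tau\in\Wh(\pi)$ is \textbf{rationally natural} if $\lim_{N\in\cN}L_r\cH_\tau(N)$ is non-empty for every $r$. It is \textbf{tame} if a positive multiple of it lies in the subgroup generated by
\begin{itemize}
\item[(a)] the images of $\Wh(\pi')$ for the finite subgroups $\pi'\leq\pi$, and
\item[(b)] the image of $\ker(K_1(\Z\pi)\to K_1(\Q\pi))$.
\end{itemize}
\end{defn}

\begin{thmx}\label{B}
Every tame element of $\Wh(\pi)$ is rationally natural.
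\end{thmx}

The proof has two parts. First, we show that the space of ways to identify a $2$-skeleton of one $\theta$-manifold with a piece of a full one is contractible. This reduces the problem to a single manifold of our choosing, and we choose the boundary of a handlebody with $g$ trivial $2$-handles. Elementary $g\times g$ matrices act on this handlebody by diffeomorphisms, but a matrix with non-zero torsion does not. The second part shows that such a matrix still acts on the rational configuration spaces of the handlebody. For finite $\pi$ the reason is that, in a fixed range of degrees, these spaces are described by tensors of order bounded independently of $g$. For large $g$ such tensors cannot detect a determinant.

Several ideas are borrowed. The first part was suggested by the $2$-type invariance of the Disc-structure space of Krannich and Kupers \cite{KK}, and by the contractible spaces of surgery data in \cite{GRW}. We use the presheaf approach to embedding calculus of \cite{BW}. The second part rests on Sullivan's theorem that rational homotopy automorphisms form an algebraic group \cite{Sul}; see \cite{BZ} for another use of Levi subgroups in this setting, and \cite{Gol} for minimal models of diagrams. Invariance theorems for real configuration spaces of simply connected manifolds were proved by different methods in \cite{CW,Idr}.

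\subsection*{Structure of the paper}
Section \ref{s2} recalls multiple disjunction and manifold calculus. Section \ref{s3} contains the reduction to a single manifold. Theorem \ref{B} is proved in Section \ref{s4}, and Theorem \ref{A} is deduced from it in Section \ref{s5}. Appendix \ref{app} proves two facts of rational homotopy theory used in Section \ref{s4}.

\section{Notation and recollections}\label{s2}

\subsection{Spaces and manifolds}
All limits, colimits and fibres of spaces are homotopy ones. Let $L$ be localisation at $H_*(-;\Q)$ \cite{Bou}, and let $L_r$ be $L$ followed by the $r$-th Postnikov section. Both functors preserve disjoint unions and finite products. Limits of local spaces are local, and the higher homotopy groups of a local space are $\Q$-vector spaces. On nilpotent spaces $L$ is the usual rationalisation. If a map of connected nilpotent spaces has connected fibre, then this fibre is nilpotent and $L$ preserves the fibre sequence \cite[Ch.~II]{HMR}.

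A pointed map is an \emph{$s$-isogeny} if $\pi_i$ of its fibre is a torsion group for $1\leq i\leq s$. It then induces isomorphisms on $\pi_i\otimes\Q$ for $2\leq i\leq s$. Such maps are closed under composition. If $g$ and $gf$ are $(s+1)$-isogenies, then $f$ is an $s$-isogeny. For nilpotent $X$, the map $X\to L_rX$ is an $r$-isogeny.

Put $B_n=B\times_{BO}BO(n)$. For $n\geq5$ the groups $\pi_2(B_n)$ and $\pi_3(B_n)$ are finite. A \emph{$\theta$-embedding} is a codimension zero embedding together with a homotopy between the two $\theta$-structures on its source. The $\theta$-manifolds diffeomorphic to $\R^n$ form an $\infty$-groupoid equivalent to $B_n$, and $\Emb^\theta(\R^n,N)$ is the fibre of $N\to B_n$. This fibre is simply connected if $N$ is full.

The \emph{handle dimension} of a manifold is the least $h$ such that it can be built from handles of index at most $h$. A compact manifold is \emph{thin} if its handle dimension is at most $2$. A \emph{skeleton} of $Y$ is a thin codimension zero submanifold $N\subset\operatorname{int}Y$ whose inclusion is $2$-connected. We write $Y\setminus N$ for the closure of the complement. We use Wall's theorem \cite[Thm.~3]{Wal}: a cobordism of dimension at least $6$ which is $2$-connected relative to one end can be built on that end from handles of index at least $3$.

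\subsection{Spaces of $h$-cobordisms}
For a compact $d$-manifold $N$, let $\cH(N)$ be the moduli space of $h$-cobordisms starting at $N$ and trivialised over $\partial N$. By the $s$-cobordism theorem, $\pi_0\cH(N)=\Wh(N)$. Extension by the trivial cobordism makes $\cH$ a functor for codimension zero embeddings (see \cite[Thm.~1.1]{GIMM}).

Given $W\in\cH(N)$ and $U\subset\operatorname{int}N$ of codimension zero, let $\CE_W(U)$ be the space of embeddings $U\times I\to W$ which are the inclusion on $U\times0$ and take $U\times1$ to the far end. If $U$ is compact of handle dimension at most $d-3$, isotopy extension gives a fibre sequence
\begin{equation}\label{ce}
\CE_W(U)\longrightarrow\cH(N\setminus U)\longrightarrow\cH(N).
\end{equation}

\begin{thm}[Goodwillie]\label{disj}
Let $Q_1,\dots,Q_a\subset N$, with $a\geq1$, be disjoint compact codimension zero submanifolds, where $Q_j$ has handle dimension $q_j\leq d-3$ relative to $Q_j\cap\partial N$. Then the cube $S\mapsto\cH(N\setminus\bigcup_{j\in S}Q_j)$ is $\sum_j(d-q_j-2)$-cartesian.
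\end{thm}

This is the multiple disjunction lemma \cite[Thm.~D]{Goo}, as stated in \cite[\S2.5]{GKK}, in different notation. Indeed, all maps in the cube are bijective on $\pi_0$. Composition with an $h$-cobordism identifies any cube of components with a cube of classifying spaces of concordance groups. The fibres of the latter in one direction form the cube of concordance embeddings treated there.

\begin{lem}\label{nilp}
If $N$ is compact and connected, every component of $\cH(N)$ is nilpotent.
\end{lem}

\begin{proof}
Fix $\tau\in\Wh(N)$. Choose disjoint skeleta $K_1,\dots,K_a$ of $N$, with $a$ large, and put $X_S=N\setminus\bigcup_{j\in S}K_j$. By Theorem \ref{disj}, each face of positive dimension of the cube $S\mapsto\cH_\tau(X_S)$ has simply connected total fibre. So all vertices have the same fundamental group $\Pi$.

We claim that $\cH_\tau(X_S)$ is simple if $S\neq\emptyset$. Take $j\in S$ and a collar $C=\partial K_j\times I\subset X_S$. Its inclusion is $2$-connected, so $\cH(C)\to\cH(X_S)$ is $1$-connected by Wall's theorem and Theorem \ref{disj}. Stacking collars makes $\cH(C)$ a grouplike $H$-space acting on $\cH(X_S)$, and the map above is an orbit map. Hence every loop in $\cH(X_S)$ is the trace of a self-homotopy of the identity. This proves the claim, and shows that $\Pi$ is abelian.

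Let $F_j$ be the total fibre of the face $S\subset\{1,\dots,j\}$, so that $F_0=\cH_\tau(N)$. There are fibre sequences $F_{j+1}\to F_j'\to F_j$, where $F_j'$ is the total fibre of a face with simple vertices. Thus $\Pi$ acts nilpotently on $\pi_iF_j'$. It therefore acts nilpotently on $\pi_iF_j$ if it does so on $\pi_{i-1}F_{j+1}$. Since $\pi_1F_{i-1}=0$ for $i\geq2$, it acts nilpotently on $\pi_iF_0$.
\end{proof}

\subsection{Manifold calculus}
Let $V$ be an $n$-manifold, $n\geq6$, which up to isotopy equivalence is built on a collar of $\partial V$ from finitely many handles of index at most $h$. Let $\cO_m(V)$ be the poset of open subsets which are the disjoint union of an open collar of $\partial V$ and at most $m$ open discs. For a contravariant functor $G$ inverting isotopy equivalences, put $T_mG(V)=\lim_{U\in\cO_m(V)}G(U)$. When we apply this to a compact manifold, we pass to its interior.

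By \cite[\S\S8--10]{Wei}, each fibre of $T_jG(V)\to T_{j-1}G(V)$ is a space of relative sections of a fibration over a finite CW pair. The pair is the space of unordered configurations of $j$ points, relative to those near the fat diagonal or near $\partial V$. It has no twisted cohomology above degree $jh$. The fibres of the fibration are total fibres of the $j$-cubes obtained by evaluating $G$ on unions of $j$ given discs. We call these section spaces the \emph{layers}. The first two of the following facts are immediate from this description.
\begin{itemize}
\item[(C1)] If $G\to G'$ is $s$-connected on $\cO_m(V)$, then $T_mG(V)\to T_mG'(V)$ is $(s-m(n+1))$-connected.
\item[(C2)] If a map $G\to G'$ of pointed functors is an $s$-isogeny on $\cO_m(V)$, then $T_mG(V)\to T_mG'(V)$ is an $(s-m(n+1))$-isogeny.
\item[(C3)] If $h\leq2$, then $\Emb^\theta(V,N)\to T_m\Emb^\theta(V,N)$ is $(2m-1)$-connected. Here embeddings take $\partial V$ to $\partial N$.
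\end{itemize}
Fact (C3) is the convergence theorem of Goodwillie, Klein and Weiss (\cite{GK} and \cite[2.5, 5.1]{GW}), applied fibrewise over $T_0$. The $\theta$-structures affect only $T_0$ and the first layer.

\section{Transplanting along $2$-skeleta}\label{s3}

Let $Y$ be a closed connected $\theta$-manifold of dimension $e$, where $5\leq e\leq d$. It need not be full. Put $c=d-e$. Let $\Sk(Y)$ be the poset of skeleta of $Y$, with $N'<N$ if $N'\subset\operatorname{int}N$.

\begin{prop}\label{span}
For every $M\in\cN$, the space
\[
\colim_{N\in\Sk(Y)^{\mathrm{op}}}\Emb^\theta(N\times D^c,M)
\]
is contractible.
\end{prop}

We need a general position statement.

\begin{lem}\label{gp}
Let $q\mapsto N_q$ be a monotone map from a finite poset $Q$ to $\Sk(Y)$. There are a monotone map $q\mapsto N'_q$ and a skeleton $N_\infty$, with $N_q>N_q'<N_\infty$, such that $\colim_QN'_q\to N_\infty$ is equivalent to the inclusion of a subcomplex of a $2$-complex.

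If moreover $N_q<N$ for all $q$ and $f\colon N\to M$ is an immersion, we may arrange that $N_\infty<N$ and that $f$ is injective on $N_\infty$.
\end{lem}

\begin{proof}
By induction over $Q$ we build finite $2$-complexes $K_q$ with compatible $2$-connected maps to $\operatorname{int}N_q$. Start from the union of the $K_{q'}$ with $q'<q$ and add a disjoint spine of $N_q$. Attach $1$-cells to make the result connected, and finitely many $2$-cells to kill the kernel on $\pi_1$. In the same way, enlarge the union of all the $K_q$ to a finite $2$-complex $K$ with a $2$-connected map to $Y$, or to $\operatorname{int}N$ in the second case. The diagram $q\mapsto K_q$ is built by attaching cells freely, so its union is its homotopy colimit.

As $e\geq5$, we may perturb $K\to Y$ to a piecewise linear embedding. In the second case, the set of pairs $x\neq y$ with $f(x)=f(y)$ is compact and is locally contained in an $e$-dimensional submanifold of $N\times N$. As $e>4$, a further small isotopy makes $f$ injective on $K$, and hence near $K$. Take $N_\infty$ and $N_q'$ to be small nested regular neighbourhoods of $K$ and $K_q$.
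\end{proof}

\begin{proof}[Proof of Proposition \ref{span}]
Let $\mathcal I(N)$ be the space of immersions $N\to\operatorname{int}M$ with a normal framing and a homotopy of $\theta$-structures. Its open subspace $\mathcal E(N)$ of injective immersions is a model for $\Emb^\theta(N\times D^c,M)$. By immersion theory \cite{Hir,Phi} there is a natural equivalence
\[
\mathcal I(N)\simeq\Map_{B_d}(N,M),
\]
and $\mathcal I(N)\to\mathcal I(N')$ is a Serre fibration for $N'<N$. When $c=0$, the latter uses that $N\setminus N'$ is connected and meets $\partial N$, so that it needs no $d$-handles.

\begin{cl}
For $N\in\Sk(Y)$ and $f\in\mathcal I(N)$, the space $\colim_{N'<N}\fib_f(\mathcal E(N')\to\mathcal I(N'))$ is contractible.
\end{cl}

Let $\mathcal I_{N'}\subset\mathcal I(N)$ be the open set of immersions which are injective on $N'$. For a fixed immersion, the poset of those $N'<N$ on which it is injective is contractible: by Lemma \ref{gp} it is non-empty, and the inclusion of each finite subposet is null-homotopic. By \cite[Thm.~A.3.1]{HA}, the map $\colim_{N'}\mathcal I_{N'}\to\mathcal I(N)$ is an equivalence. Now $\mathcal I_{N'}$ is the homotopy pullback of $\mathcal E(N')\to\mathcal I(N')\leftarrow\mathcal I(N)$, so taking fibres over $f$ proves the claim.

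The claim shows that $\colim\mathcal E$ is non-empty. After subdivision, any map from a sphere to $\colim\mathcal E$ is represented by a finite poset $Q$, a monotone map $q\mapsto N_q$ and a point $x\in\lim_q\mathcal E(N_q)$. Take $N_q'$ and $N_\infty$ from Lemma \ref{gp}. Restricting $x$ to the $N_q'$ does not change the homotopy class. The image of $x$ in
\[
\lim_q\mathcal I(N_q')\simeq\Map_{B_d}(\colim_qN_q',M)
\]
extends to some $f\in\mathcal I(N_\infty)$, because $M\to B_d$ has simply connected fibres and only cells of dimension at most $2$ are added. So our map factors through the contractible space of the claim for $(N_\infty,f)$.
\end{proof}

\begin{cor}\label{transplant}
Let $\sigma\in\Wh(Y)$ have image $\tau\in\Wh(\pi)$. If $\lim_{N\in\Sk(Y)}L_r\cH_\sigma(N\times D^c)$ is non-empty, then so is $\lim_{M\in\cN}L_r\cH_\tau(M)$.
\end{cor}

\begin{proof}
By the Yoneda lemma, a point of the first limit gives a map
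\[
\colim_N\Emb^\theta(N\times D^c,M)\longrightarrow L_r\cH_\tau(M)
\]
which is natural in $M\in\cN$. Its source is contractible.
\end{proof}

\begin{cor}\label{roots}
Sums of rationally natural elements are rationally natural. If $l\tau$ is rationally natural for some $l\geq1$, then so is $\tau$.
\end{cor}

\begin{proof}
Let $Y$ be the boundary of a thin manifold in $\cN$. It is full, of dimension $d-1$. The assignment $N\mapsto N\times D^1$ is a functor $\Sk(Y)\to\cN$. By Corollary \ref{transplant}, $\tau$ is therefore rationally natural if and only if $\lim_{\Sk(Y)}L_r\cH_\tau(N\times D^1)$ is non-empty for all $r$.

Stacking in the $D^1$-direction makes $\cH(N\times D^1)$ a grouplike homotopy associative $H$-space, whose multiplication is natural in $N$. This gives the first statement. The multiplication is homotopy commutative, since regularly homotopic embeddings of a thin $d$-manifold are isotopic when $d\geq6$. So the $l$-th power map $\cH_\tau(N\times D^1)\to\cH_{l\tau}(N\times D^1)$ is a natural rational equivalence. This gives the second.
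\end{proof}

\section{Proof of Theorem \ref{B}}\label{s4}

\begin{prop}\label{model}
Let $\sigma\in\Wh(\pi)$. Suppose that either
\begin{itemize}
\item[(a)] $\pi$ is finite, or
\item[(b)] $\sigma$ is represented by an element of $\ker(K_1(\Z\pi)\to K_1(\Q\pi))$.
\end{itemize}
Then for every $r\geq1$ there is a closed $Y\in\cN$ such that $\lim_{N\in\Sk(Y)}L_r\cH_\sigma(N)$ is non-empty.
\end{prop}

\begin{proof}[Proof of Theorem \ref{B}, assuming Proposition \ref{model}]
Apply case (b) to $\theta$. Apply case (a) to the covers of $B$ corresponding to finite subgroups of $\pi$; the resulting manifolds are in particular $\theta$-manifolds. By Corollary \ref{transplant}, the elements of types (a) and (b) in Definition \ref{tame} are rationally natural. Their negatives are of the same types, so Corollary \ref{roots} finishes the proof.
\end{proof}

The rest of this section proves Proposition \ref{model}. Fix $r$ and put
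\[
s=r(d+1),\qquad m=s+2,\qquad n=m(d+3).
\]

\subsection{The handlebody and its presheaf}
Let $Z_0$ be a thin full $\theta$-manifold of dimension $d+1$, obtained by thickening a finite $2$-complex with a $2$-connected map to $B$. For $g>6n^2$ put
\[
Z=Z_0\,\natural\,\big(\natural^g\,S^2\times D^{d-1}\big),\qquad Y=\partial Z.
\]
Give $Z$ the $\theta$-structure induced by the retraction $Z\to Z_0$ which collapses the spheres. Both $Z$ and $Y$ are full. With $\Lambda=\Q\pi$ we have
\[
\pi_2(Z)\otimes\Q=P_0\oplus P,\qquad P_0=\pi_2(Z_0)\otimes\Q,\qquad P=\Lambda^g.
\]

A $g\times g$ matrix $A$ over $\Z\pi$ defines a self-map of $Z$ over $B$ which is the identity on $Z_0$ and is given by $A$ on the spheres. By immersion theory and general position it is represented by a $\theta$-embedding $\varphi_A\colon Z\to\operatorname{int}Z$. If $A$ is invertible, the complement of its image is an $h$-cobordism on $Y$ with torsion $[A]$. If $A$ is an elementary matrix $e_{ij}(x)$ with $x\in\Z\pi$, this $h$-cobordism is trivial, so $\varphi_A$ is isotopic to a $\theta$-diffeomorphism $\gamma_{ij}(x)$ of $Z$. Let $\Gamma$ be the free group on these diffeomorphisms.

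Let $\cD$ be the $\infty$-category of $\theta$-manifolds which are disjoint unions of at most $r$ half-spaces $\R^d\times[0,\infty)$ and at most $m$ copies of $\R^{d+1}$. Its morphisms are the $\theta$-embeddings taking boundary to boundary. An open set $V\subset Z$ defines a presheaf $E_V=\Emb^\theta(-,V)$ on $\cD$. The value of $E:=E_Z$ on $a$ half-spaces and $b$ discs is the fibre of
\begin{equation}\label{conf}
\Conf_a(Y)\times\Conf_b(\operatorname{int}Z)\longrightarrow B_d^a\times B_{d+1}^b,
\end{equation}
and is simply connected. Put
\[
F=L_nE,\qquad F(V)=\Map(E_V,F).
\]
Automorphisms of $F$ act on $F(V)$, naturally in $V$.

For $U\in\cO_r(Y)$ let $V_U=\operatorname{int}Z\cup U$. This manifold has boundary $U$, and has handle dimension at most $2$ relative to it. We have
\begin{equation}\label{Tm}
F(V_U)\simeq T_mF(V_U).
\end{equation}
Indeed, the members of $\cO_m(V_U)$ are objects of $\cD$. Those containing a given configuration of at most $r$ boundary points and $m$ interior points form a cofiltered poset. So $E_{V_U}\simeq\colim_{V'\in\cO_m(V_U)}E_{V'}$ by \cite[Thm.~A.3.1]{HA}, and \eqref{Tm} follows from the Yoneda lemma.

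\begin{lem}\label{approx}
Let $U\in\cO_r(Y)$.
\begin{itemize}
\item[($i$)] At every basepoint, $\pi_i\Emb^\theta(V_U,Z)\otimes\Q\to\pi_iF(V_U)$ is an isomorphism for $2\leq i\leq s+1$.
\item[($ii$)] The restriction $F(V_U)\to F(V_\emptyset)$ is bijective on $\pi_0$ and $\pi_1$.
\item[($iii$)] The set $\pi_0F(V_\emptyset)$ is an affine space over $H^2(Z;P_0\oplus P)$. An automorphism of $F$ acts on it affinely, with linear part induced by its action on $\pi_2F(\R^{d+1})=P_0\oplus P$. Moreover
\[
[\varphi_A]=[\varphi_0]+A,\qquad A\in\operatorname{Hom}_\Lambda(P,P)\subset H^2(Z;P_0\oplus P).
\]
\end{itemize}
\end{lem}

\begin{proof}
The space $F(V_U)$ is local, so ($i$) follows from \eqref{Tm}, (C2) and (C3).

Let $Z_k\to B_{d+1}$ be obtained from $Z\to B_{d+1}$ by applying $L_k$ fibrewise. For $V'\in\cD$ the map $E(V')\to\Map_{B_{d+1}}(V',Z)$ is $4$-connected, so $L_3E(V')\simeq\Map_{B_{d+1}}(V',Z_3)$. This functor is polynomial of degree at most $1$. We thus get a map
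\begin{equation}\label{lin}
F(V_U)\longrightarrow\Map_{B_{d+1}}(V_U,Z_3),
\end{equation}
and we claim that its fibres are simply connected.

For $j\geq2$, the total fibre of $E$ on $j$ interior discs is $(j-1)(d-1)$-connected \cite[Thm.~1.1]{GW}, hence $(2j+1)$-connected. The same holds for $LE$, as all iterated fibres are simply connected. It also holds for $F$, as $n\geq3m$. So the $j$-th layer of $F(V_U)$ is simply connected. On $T_0$, and on the fibres of the fibration describing the first layer, the map $F\to L_3E$ has $3$-connected fibres. The first layer consists of sections over a $2$-dimensional pair, so the claim follows.

The target of \eqref{lin} does not depend on $U$, which gives ($ii$). As $Z$ is equivalent to a $2$-complex, we also obtain $\pi_0F(V_\emptyset)=\pi_0\Map_{B_{d+1}}(Z,Z_2)$. The fibration $Z_2\to B_{d+1}$ has fibre $K(P_0\oplus P,2)$. It corresponds to the restriction of $L_2F$ to single discs, so automorphisms of $F$ act on it. Now ($iii$) follows from obstruction theory.
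\end{proof}

\subsection{Realising a matrix by an automorphism}
Put $P^\vee=\operatorname{Hom}_\Lambda(P,\Lambda)$. Consider the tensor products over $\Q$ of one trivial $\Gamma$-module, of any dimension, with at most $j$ factors $P$ or $P^\vee$. Let $\cC_j$ be the closure of this class of $\Q[\Gamma]$-modules under subquotients and extensions. Then $\cC_j\otimes\cC_{j'}\subset\cC_{j+j'}$.

\begin{lem}\label{bounded}
For every $V\in\cD$, the $\Gamma$-module $\pi_iE(V)\otimes\Q$ lies in $\cC_{2i}$. It is finite-dimensional if $\pi$ is finite.
\end{lem}

\begin{proof}
We use rational homology and write tildes for universal covers. The homology of $\widetilde Z$ is the sum of $P$ and trivial modules. By Poincar\'e duality, that of $(\widetilde Z,\widetilde Y)$ is the sum of $P^\vee$ and trivial modules. So for $X=Y$ or $X=\operatorname{int}Z$ we have $H_i(\widetilde X)\in\cC_i$.

The space $\widetilde{\Conf}_b(X)$ is the complement in $\widetilde{\Conf}_{b-1}(X)\times\widetilde X$ of disjoint copies of $\widetilde{\Conf}_{b-1}(X)$, indexed by $\{1,\dots,b-1\}\times\pi$. The group $\Gamma$ preserves each copy and its normal orientation. The Gysin sequence and induction on $b$ give $H_i(\widetilde{\Conf}_b(X))\in\cC_i$.

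Pass to universal covers in \eqref{conf}. This exhibits $E(V)$ as a principal fibration over $\widetilde{\Conf}_a(Y)\times\widetilde{\Conf}_b(\operatorname{int}Z)$ with fibre $\Omega(\widetilde B_d^a\times\widetilde B_{d+1}^b)$, on whose homology $\Gamma$ acts trivially. Hence $H_i(E(V))\in\cC_i$.

Finally, $\pi_iE(V)\otimes\Q$ embeds in $H_{i-1}(\Omega E(V))$. By the cobar spectral sequence, the latter is built from subquotients of products $H_{j_1}\otimes\dots\otimes H_{j_l}$ of homology groups of $E(V)$, with $j_\nu\geq2$ and $\sum(j_\nu-1)=i-1$. These lie in $\cC_{2i}$. If $\pi$ is finite, all the homology groups above are finite-dimensional.
\end{proof}

\begin{prop}\label{realise}
Let $A\in GL_g(\Z\pi)$. Suppose that either \textup{(a)} $\pi$ is finite, or \textup{(b)} $A$ is a product of elementary matrices over $\Q\pi$. Then $F$ has an automorphism $\psi$ with $\psi[\varphi_1]=[\varphi_A]$ in $\pi_0F(V_\emptyset)$.
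\end{prop}

\begin{proof}
(a) The elementary matrices over $\Z\pi$ generate a Zariski dense subgroup of the derived group of $GL_g(\Lambda)$, since the closure contains all the root groups $e_{ij}(\Lambda)$. By Lemma \ref{bounded} and the inequality $g>6n^2$, Proposition \ref{levi} applies with $c=2n$. It gives an automorphism $\psi$ acting on $P_0\oplus P$ by $1\oplus A$. As $\Lambda$ is semisimple,
\[
H^2(Z;P_0\oplus P)=\operatorname{Hom}_\Lambda(\pi_2(Z)\otimes\Q,\,P_0\oplus P).
\]
So a map $Z\to Z_2$ over $B_{d+1}$ is determined up to homotopy by its effect on $\pi_2\otimes\Q$. Both $\psi[\varphi_1]$ and $[\varphi_A]$ induce $1\oplus A$.

(b) Let $\gamma=\gamma_{ij}(x)$. As $(\gamma-1)^2$ annihilates $P$ and $P^\vee$, some power of $\gamma-1$ annihilates any given module in $\cC_{2n}$. The category $\cD$ has finitely many equivalence classes of objects, so by Lemma \ref{bounded} one power annihilates all homotopy groups of $F$. By Proposition \ref{unip}, for each $l\geq1$ there is an automorphism $\gamma^{1/l}$ of $F$, unipotent on homotopy groups, whose $l$-th power is $\gamma$.

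Unipotent roots of linear maps are unique, so $\gamma^{1/l}$ acts on $P_0\oplus P$ by $1\oplus e_{ij}(x/l)$. It acts on $\pi_0F(V_\emptyset)$ by a unipotent affine map whose $l$-th power fixes $[\varphi_0]$, so it fixes $[\varphi_0]$ too. A suitable product $\psi$ of such roots therefore fixes $[\varphi_0]$ and acts on $P_0\oplus P$ by $1\oplus A$. By Lemma \ref{approx}($iii$), it sends $[\varphi_0]+1$ to $[\varphi_0]+A$.
\end{proof}

\subsection{Concentrating the $h$-cobordism on skeleta}

\begin{proof}[Proof of Proposition \ref{model}]
The number $n$ does not depend on $g$. So we may choose $g>6n^2$ such that $\sigma$ is represented by a matrix $A$ as in Proposition \ref{realise}. Write $Z=Z^-\cup(Y\times I)$ with $Y\times I$ a collar, and let $W=Z\setminus\varphi_A(Z^-)$. This is an $h$-cobordism on $Y$ with torsion $\sigma$. Put $G=L\,\CE_W$.

\begin{cl}
The space $T_rG(Y)$ is non-empty.
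\end{cl}

For $U\in\cO_r(Y)$, the inclusion $Z^-\cup(U\times I)\subset V_U$ is an isotopy equivalence. Hence, naturally in $U$,
\[
\CE_W(U)\simeq\fib_{\varphi_A}\big(\Emb^\theta(V_U,Z)\to\Emb^\theta(V_\emptyset,Z)\big).
\]
This space is simply connected by Theorem \ref{disj}. It maps to the local space
\[
\Psi(U):=\fib_{\varphi_A}\big(F(V_U)\to F(V_\emptyset)\big),
\]
so we get a natural map $G(U)\to\Psi(U)$. By Lemma \ref{approx}($ii$), $\Psi(U)$ is connected and $\pi_1\Psi(U)$ is the cokernel of $\pi_2F(V_U)\to\pi_2F(V_\emptyset)$. By Lemma \ref{approx}($i$) this cokernel vanishes, and the five lemma shows that $G(U)\to\Psi(U)$ is $s$-connected. By (C1), the map $T_rG(Y)\to T_r\Psi(Y)$ is surjective on components.

Now $T_r\Psi(Y)$ is the fibre of $\lim_UF(V_U)\to F(V_\emptyset)$ over $\varphi_A$. Let $\psi$ be given by Proposition \ref{realise}. The composite $E\to F\xrightarrow{\psi}F$ is a point of $F(Z)$. It restricts to a point of $\lim_UF(V_U)$ lying over the component $\psi[\varphi_1]=[\varphi_A]$. This proves the claim.

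Next let $X\subset Y$ be a compact codimension zero submanifold of handle dimension at most $d-3$. By \eqref{ce}, Theorem \ref{disj} and Lemma \ref{nilp}, the space $\CE_W(X)$ is connected and nilpotent. Attach to $X$ disjoint collections of handles, of indices at most $q_1,\dots,q_a\leq d-3$. By Theorem \ref{disj}, the resulting cube of values of $\CE_W$ is $\sum(d-2-q_j)$-cartesian. All its iterated fibres are connected and nilpotent, so the same estimate holds for $G$. In the language of \cite{GW}, the functor $G$ is $(d-2)$-analytic with excess $0$ on submanifolds of handle dimension at most $d-3$. The proof of \cite[Thm.~2.3]{GW} uses only such submanifolds. It shows that $G(X)\to T_rG(X)$ is $(r+1)$-connected.

Finally let $N\in\Sk(Y)$ and $X=Y\setminus N$. By van Kampen's theorem and excision, $(X,\partial X)$ is $2$-connected. So $X$ has handle dimension at most $d-3$ by Wall's theorem. We obtain maps, natural in $N$,
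\[
T_rG(Y)\longrightarrow T_rG(X)\longrightarrow L_rT_rG(X)\xleftarrow{\ \simeq\ }L_r\CE_W(X)\longrightarrow L_r\cH_\sigma(N).
\]
A point of $T_rG(Y)$ thus gives a point of $\lim_NL_r\cH_\sigma(N)$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s5}

\subsection{Tameness}

\begin{lem}\label{FJ}
If $\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture with coefficients in $\Z$, then every element of $\Wh(\pi)$ is tame.
\end{lem}

\begin{proof}
By work of L\"uck \cite{Luc} and Grunewald \cite{Gru} (see \cite[\S1]{LRRV}), the conjecture implies that $K_1(\Z\pi)\otimes\Q$ is spanned by the images of the maps
\[
H_{1-t}(Z_\pi(C);\Q)\otimes K_t(\Z C)\longrightarrow K_1(\Z\pi)\otimes\Q,\qquad t=1,0,-1.
\]
Here $C$ runs over the finite cyclic subgroups and $Z_\pi(C)$ is the centraliser. These maps are given by assembly followed by induction along $Z_\pi(C)\times C\to\pi$, so they are natural in the coefficient ring.

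For $t=1$ the image is induced from $C$. For $t=0$ the group $K_0(\Z C)\otimes\Q$ is spanned by the free module \cite{Swa}, so the image is spanned by group elements and vanishes in $\Wh(\pi)\otimes\Q$. For $t=-1$ the image vanishes in $K_1(\Q\pi)\otimes\Q$, because $K_{-1}(\Q C)=0$. Clearing denominators gives the result.
\end{proof}

\subsection{A correspondence between moduli spaces}
Let $\tau$ be rationally natural and fix $s\geq2$. In this section put $m=s+2$ and $r=s+2+m(d+1)$. Choose a point of $\lim_\cN L_r\cH_\tau$. Taking fibres over it defines a functor
\[
\Xi(N):=\fib\big(\cH_\tau(N)\to L_r\cH_\tau(N)\big)
\]
on $\cN$. The space $\Xi(N)$ is non-empty. By Lemma \ref{nilp}, its homotopy groups $\pi_i$ are torsion for $1\leq i\leq r$. It need not be connected.

Call a space \emph{negligible} if it is connected and its homotopy groups in degrees below $r$ are torsion. Let $U\subset\operatorname{int}N$ be thin. Then $N\setminus U$ is full, and $\cH_\tau(N\setminus U)\to\cH_\tau(N)$ has simply connected fibre by Theorem \ref{disj}. As $L$ preserves this fibre sequence,
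\begin{equation}\label{negl}
\text{the fibres of }\ \Xi(N\setminus U)\to\Xi(N)\ \text{ are negligible.}
\end{equation}

Fix $\xi\in\Xi(N)$, with underlying $h$-cobordism $W_\xi$ from $N$ to $N'$. The $\theta$-structure extends uniquely over $W_\xi$ and makes $N'$ full. For a thin $\theta$-manifold $U$ of dimension $d$, define two spaces, both contravariant in $U$:
\begin{itemize}
\item $\cK(U)$ is the space of $\theta$-embeddings $e\colon U\to\operatorname{int}N$ with a lift of $\xi$ to $\Xi(N\setminus e(U))$;
\item $\cW(U)$ is the space of such $e$ with a lift of $W_\xi$ to $\cH(N\setminus e(U))$.
\end{itemize}
By \eqref{ce}, $\cW(U)$ is the space of $\theta$-embeddings $U\times I\to W_\xi$ taking ends to ends. Composing $\cK(U)\to\cW(U)$ with restriction to the two ends gives
\[
\Emb^\theta(U,N)\xleftarrow{\ p\ }\cK(U)\xrightarrow{\ q\ }\Emb^\theta(U,N').
\]
The fibres of $p$ are negligible by \eqref{negl}.

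\begin{lem}\label{embiso}
The map $q$ has connected fibres and is an $s$-isogeny at every basepoint.
\end{lem}

\begin{proof}
Both restriction maps out of $\cW(U)$ have simply connected fibres by Theorem \ref{disj}. As $p$ has connected fibres, $\cK(U)\to\cW(U)$ is bijective on $\pi_0$ and surjective on $\pi_1$. Hence $q$ has connected fibres.

Suppose that $U$ is a disc. Taking colimits over the $\infty$-groupoid $B_d$ of $\theta$-discs turns $p$ and $q$ into maps $N\leftarrow\overline\cK\to N'$, without changing their fibres. The core of $U\times I$ gives a homotopy between the two composites $\overline\cK\to W_\xi$. Since $N\to W_\xi\leftarrow N'$ are equivalences, the fibres of $q$ are equivalent to those of $p$, and so are negligible.

Suppose that $U=U_0\sqcup D^d$ is a union of discs. The map induced by $q$ on the fibres of restriction to $U_0$ is the map $q$ for one disc in $N\setminus e(U_0)$. By induction on the number of discs, the fibres of $q$ are again negligible.

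Now let $U$ be any thin manifold and choose a basepoint in $\cK(U)$. By the last paragraph and (C2), the maps $T_mp$ and $T_mq$ are $(s+1)$-isogenies. By (C3), the maps from $\Emb^\theta(U,N)$ and $\Emb^\theta(U,N')$ to their approximations $T_m$ are $(2m-1)$-connected. So the composite
\[
\cK(U)\longrightarrow T_m\cK(U)\xrightarrow{T_mp}T_m\Emb^\theta(U,N)
\]
is an $(s+1)$-isogeny, and its first map is an $s$-isogeny. Composing this first map with $T_mq$ shows that $q$ is an $s$-isogeny.
\end{proof}

Let $\cM$ be the moduli space of closed full $\theta$-manifolds of dimension $d$. Let $\cT$ be the space of pairs $(N,\xi)$ with $N\in\cM$ and $\xi\in\Xi(N)$. Taking the two ends of $W_\xi$ gives maps $p,q\colon\cT\to\cM$.

\begin{prop}\label{corr}
For every $M\in\cM$ there is a point of $\cT$ over $M$ at which both $p$ and $q$ are $s$-isogenies.
\end{prop}

\begin{proof}
The fibre of $p$ is $\Xi(M)$, so $p$ is an $s$-isogeny at every point. Let $K$ be a skeleton of $M$. Let $\cM_K$ be the space of $N\in\cM$ with a $\theta$-embedding of $K$, and let $\cT_K$ be the space of such data together with a point of $\Xi(N\setminus K)$. There are maps $p_K,q_K\colon\cT_K\to\cM_K$ covering $p$ and $q$, and $p_K$ is an $s$-isogeny at every point.

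Taking complements identifies $\cM_K$ with the moduli space of compact full $\theta$-manifolds $X$ with boundary $\partial K$. Each of them contains the collar $C=\partial K\times I$, which is itself an object of $\cN$. So a single point $\xi_0\in\Xi(C)$ determines a section $z$ of $p_K$.

The far end $C'$ of $W_{\xi_0}$ is a $d$-dimensional $h$-cobordism from $\partial K$ to itself, and $q_Kz$ is the map $X\mapsto C'\cup X$. As $\dim\partial K\geq5$, the cobordism $C'$ is invertible. Hence $q_Kz$ is an equivalence.

Take $z(M\setminus K)$ as basepoint. The map $z$ is injective on $\pi_i$, and the kernels of $p_K$ and $q_K$ are both normal complements to its image. These kernels are the homotopy groups of the respective fibres. For $i\geq2$ they are isomorphic. For $i=1$, write $T=\ker p_K$. The image of $\ker q_K$ under $p_K$ is isomorphic to $q_K(T)$, so $\ker q_K$ is an extension of a quotient of $T$ by a subgroup of $T$, and is torsion. Thus $q_K$ is an $s$-isogeny.

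Finally, the fibre of $\cT_K\to\cT$ is $\cK(K)$, and the fibre of $\cM_K\to\cM$ over $N'$ is $\Emb^\theta(K,N')$. So there is a fibre sequence
\[
\fib\big(\cK(K)\xrightarrow{q}\Emb^\theta(K,N')\big)\longrightarrow\fib(q_K)\longrightarrow\fib(q\colon\cT\to\cM).
\]
By Lemma \ref{embiso}, the first space is connected and has torsion homotopy groups in degrees up to $s$. Hence $q\colon\cT\to\cM$ is an $s$-isogeny.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\theta$ be the tangential $2$-type of $M$ and let $\tau=\tau(W,M)$. By Lemma \ref{FJ} and Theorem \ref{B}, $\tau$ is rationally natural. Fix $s$, and let $\cT_0$ be the component of the point given by Proposition \ref{corr}. By the $s$-cobordism theorem, $\cT_0$ carries a bundle with fibre $W$. This gives a map $\cT_0\to B\Diff(W)$, where diffeomorphisms preserve the ends. Its restrictions to the ends,
\begin{equation}\label{final}
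B\Diff(M)\longleftarrow\cT_0\longrightarrow B\Diff(M'),
\end{equation}
are $p$ and $q$ followed by the map which forgets $\theta$-structures.

The fibre of this forgetful map over $N$ is the space of full $\theta$-structures on $N$. The fibre of $\theta$ has no homotopy above degree $1$, so neither does this space of structures. Moreover, evaluation at a point embeds its fundamental group in $\pi_1(\fib\theta)$. The map $\pi_1(\fib\theta)\to\pi$ has finite kernel. The trace of a loop of maps $N\to B$ centralises the image of $\pi_1(N)$, which is all of $\pi$.

So the forgetful map is an isomorphism on $\pi_j$ for $j\geq3$, and it is an $s$-isogeny if the centre of $\pi$ is torsion. Therefore both maps in \eqref{final} are isomorphisms on $\pi_j\otimes\Q$ for $3\leq j\leq s$, and also for $j=2$ if the centre is torsion. For $i<s$, the image of $\pi_{i+1}(\cT_0)\otimes\Q$ is the required subspace of $\pi_i(\Diff(W))\otimes\Q$. As $s$ was arbitrary, this proves ($i$) and the first statement of ($ii$).

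The rational homotopy type of a connected topological group is determined by its rational homotopy groups, so in case ($ii$) we have $\Diff_0(M)\simeq_\Q\Diff_0(M')$. Passing to universal covers in \eqref{final} gives $L_sB\Diff_0(M)\simeq L_sB\Diff_0(M')$.
\end{proof}

\appendix

\section{Automorphisms of rational presheaves}\label{app}

Let $\cD$ be any small $\infty$-category. Let $F$ be a presheaf on $\cD$ of (unpointed) simply connected $n$-truncated rational spaces. Its homotopy groups are presheaves of $\Q$-vector spaces.

\subsection{Roots of unipotent automorphisms}
The following argument is of the kind used by Dror and Zabrodsky \cite{DZ}. It needs no finiteness hypothesis.

\begin{prop}\label{unip}
Let $\gamma$ be an automorphism of $F$ such that some power of $\gamma-1$ annihilates all homotopy groups of $F$. For every $l\geq1$ there is an automorphism with the same property whose $l$-th power is homotopic to $\gamma$.
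\end{prop}

\begin{proof}
Filter each $\pi_iF$ by the images of the powers of $\gamma-1$. Refine the Postnikov tower accordingly, to a finite tower $F=F_k\to\dots\to F_0=*$. Thus $F_j\to F_{j-1}$ is classified by some $\kappa_j\in H^{i+1}(F_{j-1};V_j)$, where $V_j$ is a filtration quotient of $\pi_iF$, for some $i$, and $H^a(-;V)=\pi_0\Map(-,K(V,a))$.

Let $U_j\leq\pi_0\mathrm{Aut}(F_j)$ consist of the automorphisms which preserve the filtrations and act trivially on their quotients. We show by induction that $U_j$ is divisible. This suffices, as $\gamma\in U_k$.

By the Serre spectral sequence, $U_{j-1}$ acts nilpotently on each presheaf $H_b(F_{j-1};\Q)$. By the spectral sequence
\[
\operatorname{Ext}^a(H_b(F_{j-1};\Q),V_j)\Longrightarrow H^{a+b}(F_{j-1};V_j),
\]
with $\operatorname{Ext}$ taken in presheaves of chain complexes, it acts nilpotently on each of these cohomology groups.

The image of $U_j\to U_{j-1}$ is the stabiliser of $\kappa_j$. A unipotent $\Q$-linear map fixes every vector fixed by one of its positive powers. So this stabiliser is closed under roots in $U_{j-1}$, and is divisible. The kernel of $U_j\to U_{j-1}$ is the image of the group $H^i(F_{j-1};V_j)$ of fibrewise translations, on which $U_j$ acts nilpotently. So $U_j$ is obtained from a divisible group by finitely many central extensions with divisible kernel. It is therefore divisible.
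\end{proof}

\subsection{From special to general linear symmetry}
Let $\Lambda$ be a finite-dimensional semisimple $\Q$-algebra and let $P=\Lambda^g$. Let $\mathbf G=GL_g(\Lambda)$, regarded as an algebraic group over $\Q$, and let $\mathbf S$ be its derived group. A representation of $\mathbf G$ or $\mathbf S$ has \emph{order at most $j$} if it is a sum of summands of tensor products of at most $j$ factors $P$ or $P^*$. For $\Lambda=\Q\pi$ the linear dual $P^*$ is isomorphic to $P^\vee$.

\begin{lem}\label{inv}
If $j<g$, every $\mathbf S$-invariant vector in a $\mathbf G$-representation of order at most $j$ is $\mathbf G$-invariant.
\end{lem}

\begin{proof}
Over $\overline\Q$ we have $\mathbf G=\prod_\chi GL_{gn_\chi}$ and $\mathbf S=\prod_\chi SL_{gn_\chi}$. The $\mathbf S$-invariants are a sum of characters $\prod_\chi\det_\chi^{a_\chi}$. The scalars of the factor $\chi$ act on such a character with weight $a_\chi gn_\chi$. This weight has absolute value at most $j$, so $a_\chi=0$.
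\end{proof}

\begin{prop}\label{levi}
Suppose that the homotopy groups of $F$ are finite-dimensional. Let $\Gamma$ be a free group with homomorphisms $\Gamma\to\pi_0\mathrm{Aut}(F)$ and $\Gamma\to\mathbf S(\Q)$, the second with Zariski dense image. Suppose that, for some $c\geq1$:
\begin{itemize}
\item every composition factor of every $\Gamma$-module $\pi_iF(V)$ is restricted from an $\mathbf S$-representation of order at most $c$;
\item for some object $V_0$ we have $\pi_2F(V_0)=P_0\oplus P$ as $\Gamma$-modules, with $P_0$ trivial.
\end{itemize}
If $g>3cn$, then for every $A\in\mathbf G(\Q)$ there is an automorphism of $F$ acting on $\pi_2F(V_0)$ by $1\oplus A$.
\end{prop}

\begin{proof}
\emph{Step 1: weights.} By \cite{Sul,BG}, the values of $F$ are modelled contravariantly by minimal algebras $(\Sym X,d)$, with $X$ finite-dimensional and concentrated in degrees $2,\dots,n$. Mapping spaces are given by $\operatorname{Hom}(\Sym X,\Omega_\bullet\otimes\Sym X')$, where $\Omega_\bullet$ denotes polynomial forms on simplices.

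Give a generator of degree $i$ the \emph{weight} $i-1$, let weights add under products, and give $\Omega_\bullet$ weight $0$. The weight of a monomial is its degree minus its length. So the differential, being decomposable, does not raise weights, and neither does any map $\Sym X\to\Omega_k\otimes\Sym X'$.

Adjoin a variable $t$ of degree $0$ and weight $1$, and use it to make differentials and maps homogeneous. The resulting Rees algebras are cofibrant among commutative differential graded $\Q[t]$-algebras with degrees in $\Z$ and a second grading by non-negative weights. Mapping spaces in this model category are again computed using $\Omega_\bullet$ \cite{Hin}. So the Rees construction is fully faithful as a functor of $\infty$-categories.

\emph{Step 2: a minimal strict model.} The $\infty$-category $\cD$ is a localisation of a poset $J$ in which each element has finitely many predecessors; see \cite[Thm.~6.3.7.1]{Ker}, whose proof produces the face poset of a nonsingular simplicial set. Restriction of diagrams to $J$ is fully faithful. By \cite[Prop.~1.3.4.25]{HA}, we may represent $F$ by a strict $J$-diagram $\mathcal B$ of weight-graded $\Q[t]$-algebras.

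We construct a quasi-isomorphism $\cA\to\mathcal B$ with
\[
\cA(u)=\Q[t]\otimes\Sym\Big(\bigoplus_{v\leq u}X_v\Big),
\]
by induction on $u$ and then on the weight $w\geq1$. Given the $X_v$ for $v<u$ and the part of $X_u$ of weight less than $w$, we have an algebra mapping to $\mathcal B(u)$. Attach generators of weight $w$ along a basis of the weight $w$ cohomology of the mapping cone. They contribute only linearly in weight $w$, so the map becomes a quasi-isomorphism in that weight. The diagram $\cA$ is projectively cofibrant. Hence every automorphism of $F$ is represented by a quasi-isomorphism $\cA\to\cA$, and conversely.

Let $I(u)=\bigoplus_{v\leq u}X_v$ be the complex of indecomposables of $\cA(u)/t$. Its cohomology is a homotopy invariant of cofibrant algebras. So it is naturally dual to $\pi_*F(u)$, and it lies in weights less than $n$. By construction there is an exact sequence of complexes
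\[
0\longrightarrow\bigoplus_{v<u}X_v\longrightarrow I(u)\longrightarrow X_u\longrightarrow0,
\]
with zero differential on $X_u$. It is natural for endomorphisms of $\cA$. Induction on $u$ now gives three facts.
\begin{itemize}
\item[(1)] $X_u$ is finite-dimensional and lies in weights less than $n$.
\item[(2)] A quasi-isomorphism $\cA\to\cA$ is invertible on each $X_u$, and so is an automorphism. As $\Gamma$ is free, its action therefore lifts to a strict action on $\cA$ (using inverses to correct the variance).
\item[(3)] Each composition factor of the $\Gamma$-module $X_u$ is dual to a composition factor of some $\pi_iF(v)$ with $v\leq u$.
\end{itemize}

Let $R_u\subset\cA(u)$ be the part of weight less than $n$. It is finite-dimensional, and is spanned by products of fewer than $n$ generators. By (3), its composition factors are $\mathbf S$-representations of order at most $cn$. By (1), an automorphism of $\cA$ is the same as a family of linear automorphisms of the $R_u$ which preserves the following structure:
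\begin{equation}\label{tensors}
\begin{gathered}
\text{the two gradings, the elements $1$ and $t$, the differential,}\\
\text{the maps $R_u\to R_{u'}$ for $u\leq u'$, and the products of total weight less than $n$.}
\end{gathered}
\end{equation}
These conditions define a closed subgroup scheme $\mathbf A\leq\prod_uGL(R_u)$.

\emph{Step 3: a Levi subgroup.} Let $\mathbf B$ be the Zariski closure of the image of $\Gamma$ in $\mathbf A\times\mathbf S$. It surjects onto $\mathbf S$. Subspaces and linear maps which are compatible with $\Gamma$ are compatible with $\mathbf B$. So the kernel of $\mathbf B\to\mathbf S$ acts trivially on the composition factors of each $R_u$, and is pro-unipotent. By the Levi decomposition for pro-affine algebraic groups in characteristic zero \cite{HM}, the map $\mathbf B\to\mathbf S$ has a section. Thus $\mathbf S$ acts on $\cA$, and each $R_u$ is an $\mathbf S$-representation of order at most $cn$.

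\emph{Step 4: extension to $\mathbf G$.} By Lemma \ref{inv}, every $\mathbf S$-equivariant map between $\mathbf G$-representations of order at most $cn$ is $\mathbf G$-equivariant. Applying this to idempotents shows that each $R_u$ extends to a $\mathbf G$-representation of order at most $cn$. Each piece of structure in \eqref{tensors} is given by $\mathbf S$-invariant vectors in tensor products of at most three of the $R_u$ and their duals. As $g>3cn$, Lemma \ref{inv} shows that these vectors are $\mathbf G$-invariant. So $\mathbf G$ acts on $\cA$, and each $A\in\mathbf G(\Q)$ gives an automorphism of $F$.

Finally, $\pi_2F(V_0)$ is dual to a subquotient of some $R_u$, so it has order at most $cn$ as a $\mathbf G$-representation. Its identification with $P_0\oplus P$ is equivariant for $\Gamma$, hence for $\mathbf B$, hence for $\mathbf S$. By Lemma \ref{inv} it is equivariant for $\mathbf G$.
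\end{proof}

\end{document}
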